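# On the blowup and lifespan of small perturbations of decelerating Friedmann solutions to the Einstein–Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flat Friedmann solution on $\mathbb T^3$ of the Einstein–Euler equations, with pressure $K\rho$ and no cosmological constant, is nonlinearly unstable to the future for every $0<K<1$. Arbitrarily small smooth perturbations form shocks, and their maximal developments are geodesically incomplete. In plane symmetry this happens for every small inhomogeneous perturbation. For Gowdy symmetric perturbations of size $\varepsilon$ with a nontrivial acoustic part, we compute $\lim\varepsilon T_\varepsilon^{2K/(1+K)}$, where $T_\varepsilon$ is the lifespan. We also prove the instability half of the conjectured threshold for fluids on prescribed decelerating spacetimes, including the critical case. On $\mathbb R^3$ we prove breakdown for compactly supported perturbations when $1/3\le K<1$.

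**Keywords:** Einstein–Euler equations, Friedmann solution, shock formation, lifespan, radiation field.

**2020 Mathematics Subject Classification:** 35Q76, 35L67, 83C05, 83F05.

## §1. Introduction and main results

We consider the Einstein–Euler equations
$$\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\;g=(1+K)\rho\,u\otimes u+K\rho\,g,\qquad 0<K<1,\tag{1.1}$$
near the flat Friedmann solution
$$\bar g=-dt^2+t^{2\alpha}(dx^2+dx_2^2+dx_3^2),\qquad \bar\rho=\frac{3\alpha^2}{t^2},\qquad \bar u=\partial_t,\qquad \alpha=\frac{2}{3(1+K)}.\tag{1.2}$$
The case $K=1/3$ is the standard model of the radiation era. The solution (1.2) is future geodesically complete. The problem of future stability asks, first of all, whether its small smooth perturbations are complete as well.

With a positive cosmological constant, the expansion accelerates and the Friedmann solutions are stable for $0<K\le1/3$; see [15], [18], [21], [22]. For the decelerating solutions (1.2), much less is known.

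* Rendall and Ståhl [19] proved breakdown of plane symmetric solutions of the Einstein–Euler equations with steep initial gradients.
* Pen and Turok [17] argued on physical grounds that small sound waves break in the radiation era.
* Marshall [16] observed shocks numerically for Gowdy symmetric data near (1.2), for all $K>0$.
* Harada [6] found that (1.2) on $\mathbb R^3$ is unstable for $K\ge1/3$ under perturbations whose gradient has a jump.

There are further results when the metric is prescribed. Speck [23] proved instability for $K=1/3$ by conformal invariance and Christodoulou's theorem [2]; see [10] for recent work on small data shocks without gravity. On $\mathbb T^3$ with scale factor $t^\alpha$, $\alpha<1$, Fajman, Ofner, Oliynyk and Wyatt [5] proved stability for $0<K<1-\frac2{3\alpha}$, and shock formation for dust and radiation. The computations in [4] led to the conjecture that this condition is sharp.

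To our knowledge, breakdown of arbitrarily small smooth perturbations of (1.2) under the coupled equations has not been proved for any $0<K<1$. We prove it for all such $K$.

Let $x$ range over a circle $\mathbb T$ of any length. Gowdy symmetric solutions in areal coordinates have the form
$$\begin{aligned}g&=-N^2ds^2+\Lambda^2dx^2+e^{2s}\big(e^P(dx_2+Q\,dx_3)^2+e^{-P}dx_3^2\big),\\ u&=N^{-1}\cosh\beta\,\partial_s+\Lambda^{-1}\sinh\beta\,\partial_x,\end{aligned}\tag{1.3}$$
where all functions depend on $(s,x)$. Plane symmetry means $P=Q=0$. Put $\kappa=\sqrt K$ and
$$c=\frac N\Lambda,\qquad \partial=c\,\partial_x,\qquad \Omega=\frac{N^2\rho}{3},\qquad z=\frac{\kappa}{1+K}\ln\Omega,$$
$$w_\pm=\beta\pm z,\qquad X_\pm=\big((\partial_s\mp\partial)P,\ e^P(\partial_s\mp\partial)Q\big).$$
Here $w=(w_+,w_-)$ describes sound waves and $X=(X_+,X_-)$ describes gravitational waves. For (1.2) one has $s=\alpha\ln t$, $N=e^{s/\alpha}/\alpha$, $\Lambda=e^s$, $w=0$ and $X=0$.

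Initial data are posed at $s=0$. They are always smooth and satisfy the constraint equations. We denote by $[0,s_*)$ the maximal interval of smooth existence.

**Theorem 1.1.** *Let $0<K<1$.*

(i) *There is $\varepsilon_0>0$ such that $s_*<\infty$ for all data with*
$$\|(w,X,\ln(\alpha c))\|_{C^1}\le\varepsilon_0,\qquad \|X\|_{C^1}^2<\varepsilon_0\int_{\mathbb T}|\partial_xw|\,dx.\tag{1.4}$$
*The functions $\ln N$, $\ln\Lambda$, $\ln\rho$, $\beta$, $X$ and the total variation of $w$ are bounded on $[0,s_*)$. Along some sound ray,*
$$\operatorname{div}u\le-\frac{1}{C(s_*-s)}\qquad\text{for } s \text{ near } s_*.\tag{1.5}$$
*The maximal Cauchy development is future timelike geodesically incomplete.*

(ii) *Consider a family of data with*
$$w=\varepsilon w^0+o(\varepsilon),\qquad X=O(\varepsilon),\qquad (N,\Lambda)=(1/\alpha,1)+o(1)\qquad\text{in }C^2,\tag{1.6}$$
*where $w^0$ is smooth and nonconstant. Then the proper time $T_\varepsilon=\int_0^{s_*}N(s,x)\,ds$ satisfies, uniformly in $x$,*
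$$\lim_{\varepsilon\to0}\varepsilon\,T_\varepsilon^{\frac{2K}{1+K}}=\frac{4K}{(1-K^2)\,\mathcal F},\qquad \mathcal F=\max_{x,\pm}\big(-F_\pm'(x)\big)>0.\tag{1.7}$$
*Here $F_\pm$ is the radiation field of $w^0$, constructed in Lemma 2.1.*

Next, prescribe the metric $\bar g$ in (1.2) with an arbitrary $0<\alpha<1$, and consider the relativistic Euler equations alone. Take plane symmetric flows with $u$ as in (1.3). Define $w$ as above, but with $\Omega=\rho\,t^{3\alpha(1+K)}$.

**Theorem 1.2.** *Let $0<\alpha<1$, $0<K<1$ and $\nu=\frac32\big(K-1+\frac2{3\alpha}\big)\ge0$. If the total momentum vanishes and $w|_{t=1}$ is nonconstant and sufficiently small in $C^1$, then $\partial_xw$ blows up in finite time while $w$ stays bounded. If in addition $w|_{t=1}=\varepsilon w^0+o(\varepsilon)$ in $C^2$, with $w^0$ smooth and nonconstant, then the lifespan in $t$ satisfies*
$$\lim_{\varepsilon\to0}\varepsilon\,T_\varepsilon^{\alpha\nu}=\frac{2\alpha\nu}{(1-K)\mathcal F}\quad(\nu>0),\qquad \lim_{\varepsilon\to0}\varepsilon\ln T_\varepsilon=\frac{2}{(1-K)\mathcal F}\quad(\nu=0).\tag{1.8}$$

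The last theorem concerns the coupled equations again.

**Theorem 1.3.** *Let $1/3\le K<1$. There is a family of spherically symmetric data for (1.1) on $\mathbb R^3$ with the following properties. They agree with the data of (1.2) outside a fixed annulus, they converge to those data in $C^\infty$, and each of their maximal developments contains a future incomplete flow line of $u$.*

**Remark 1.1.** Every smooth $w^0$ with $\int(w^0_++w^0_-)\,dx=0$ occurs in (1.6), for a family converging to the Friedmann data in $C^\infty$; see §2. Hence future stability on $\mathbb T^3$ fails in every Sobolev norm.

**Remark 1.2.** In plane symmetry $X=0$, so the second condition in (1.4) only says that $w$ is nonconstant. If $w$ is constant, the constraint forces $\beta=0$. The solution is then spatially homogeneous and global, with $\partial_s\ln\Omega=\frac32(1-K)(1-\Omega)$. Thus *a plane symmetric solution with data near those of (1.2) is globally smooth if and only if it is spatially homogeneous.*

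**Remark 1.3.** Theorem 1.2 shows that the condition in [5] is sharp and that the critical line belongs to the unstable side.

**Remark 1.4.** We do not treat $K\in\{0,1\}$, or the nearly pure gravitational waves excluded by (1.4). We do not settle the case of localized perturbations on $\mathbb R^3$ with $K<1/3$. We also make no claim about generic perturbations without symmetry.

We now describe the proof. Its scheme comes from the work of Li, Witt and Yin [14] on radial 2-D wave equations, which builds on John [8], [9] and Hörmander [7]. In that scheme, the radiation field of the linearized problem supplies the data at a late time. An $L^1$ estimate for characteristic derivatives, unaffected by the Riccati term, then controls the solution itself up to blowup. Finally, a Riccati equation determines the lifespan. Here cosmic expansion takes the place of radial spreading.

In [14], transversal waves cross the blowup strip once. On a torus, the opposite sound wave and the gravitational waves cross a given ray an unbounded number of times as $\varepsilon\to0$. They are as large as the breaking wave, and for $K>1/3$ they all grow. We remove their effect by corrections that involve only deviations from spatial means. These corrections are small because the length of the torus, measured in Hubble radii, tends to zero. The one dangerous mean is controlled by the momentum constraint.

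In §2 we reduce the equations and construct the radiation field. In §3 we prove the estimates that hold up to blowup. In §4 we bound the lifespan from both sides and prove Theorems 1.1 and 1.2. Theorem 1.3 is proved in §5. The appendix derives the reduced equations and recalls two standard facts.

We use the following notation.

* *Case I* is the coupled problem of Theorem 1.1. *Case II* is the problem of Theorem 1.2, in which $X=0$.
* $q_0=\frac1\alpha-1$, $\ m=\frac{3K-1}2$, $\ \nu=m+q_0$ and $\gamma_0=\frac{1-K}2$. In Case I, $q_0=m+1$ and $\nu=3K=2m+1$.
* $|w|=|w_+|+|w_-|$, and similarly for $X$ and for derivatives.

## §2. The reduced system and its radiation field

### Part 1. The reduced system

Let $v=\tanh\beta$ and $\xi_\pm=\frac18|X_\pm|^2$. Set
$$\begin{aligned}E&=3\Omega(\cosh^2\beta+K\sinh^2\beta)+\xi_++\xi_-,\\ S&=3\Omega(\sinh^2\beta+K\cosh^2\beta)+\xi_++\xi_-,\\ J&=3(1+K)\Omega\cosh\beta\sinh\beta+\xi_+-\xi_-,\end{aligned}$$
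$$\lambda_\pm=\frac{v\pm\kappa}{1\pm\kappa v},\qquad D_\pm=\partial_s+\lambda_\pm\partial .$$
By Lemma A.1, equations (1.1) for (1.3) reduce to the closed system
$$D_\pm w_\pm=f_\pm,\qquad \partial_s\ln c=q,\tag{2.1}$$
$$(\partial_s\pm\partial)X_\pm=(q-1)X_\pm-X_\mp+X_\mp^{(2)}\big(X_\pm^{(2)},-X_\pm^{(1)}\big).\tag{2.2}$$
Here superscripts denote components, $q=2-\frac32(1-K)\Omega$, and
$$f_\pm=\frac J2-\frac{\lambda_\pm}2(E-1)\mp\frac{2\kappa}{1\pm\kappa v}\pm\frac{\kappa}{1+K}\big(3+S-\lambda_\pm J\big).\tag{2.3}$$
The only constraint is
$$\int_{\mathbb T}J\,\frac{dx}c=0,\tag{2.4}$$
and it is preserved by the evolution. The metric is recovered from
$$2\partial_s\ln\Lambda=E-1,\qquad 2\partial_s\ln N=S+3,\qquad 2\,\partial\ln N=-J.\tag{2.5}$$

To obtain the data of Remark 1.1, take $c=1/\alpha$, $X=0$ and $w=\varepsilon w^0$. Then add to $\beta$ a constant of size $O(\varepsilon^2)$, chosen by the implicit function theorem so that (2.4) holds.

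To first order,
$$E=3+\tfrac{3(1+K)}\kappa z,\qquad S=KE,\qquad J=3(1+K)\beta,\qquad \lambda_\pm=\pm\kappa+(1-K)\beta .$$
Hence the linear part of (2.3) is $\frac{1+3K}2\beta\mp\frac32(1-K)z=mw_\pm+w_\mp$.

In Case II, formula (A.3) gives (2.1) with
$$q=q_0,\qquad f_\pm=\frac{(3K-1)v}{1\pm\kappa v}.$$
The total momentum $e^{4s}\int(1+K)\rho\cosh\beta\sinh\beta\,dx$ is conserved, so (2.4) holds at all times. No coefficient depends on $z$ in this case.

In both cases, therefore,
$$f_\pm=mw_\pm+bw_\mp+O(|w|^2+|X|^2),\tag{2.6}$$
with $b=1$ in Case I and $b=m$ in Case II.

### Part 2. The radiation field

Let $\bar c=e^{q_0s}/\alpha$ and $\theta=\kappa\bar c/q_0$. The linearized acoustic system is
$$(\partial_s\pm\kappa\bar c\,\partial_x)W_\pm=mW_\pm+bW_\mp,\qquad W|_{s=0}=w^0.\tag{2.7}$$

**Lemma 2.1.** *There are $F_\pm\in C^\infty(\mathbb T)$ of mean zero such that, uniformly in $x$,*
$$e^{-ms}\,\partial_xW_\pm\big(s,x\pm\theta(s)\big)\to F_\pm'(x)\qquad(s\to\infty).$$
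*Moreover, $\mathcal F>0$ unless $w^0$ is constant.*

**Proof.** Write $W_\pm=e^{ms}\sum_ka_k^\pm(s)e^{ik(x\mp\theta)}$. Then $(a_k^\pm)'=be^{\pm2ik\theta}a_k^\mp$. For $k\ne0$ put
$$\tilde a_k^\pm=a_k^\pm\mp\frac{b\,e^{\pm2ik\theta}}{2ik\kappa\bar c}\,a_k^\mp .$$
Since $\theta'=\kappa\bar c$, we have $|\tilde a_k-a_k|+|\tilde a_k'|\le Ce^{-q_0s}|a_k|$, uniformly in $k\neq0$.

Apply Gronwall's inequality in both time directions, to $a_k$ on a fixed initial interval and to $\tilde a_k$ afterwards. It follows that $a_k(\infty)$ exists and that
$$C^{-1}|a_k(0)|\le|a_k(s)|\le C|a_k(0)|,\qquad 0\le s\le\infty .$$
Set $F_\pm=\sum_{k\neq0}a_k^\pm(\infty)e^{ikx}$. The stated limit follows by dominated convergence. If $w^0$ is nonconstant, one of $F_\pm$ is a nonconstant periodic function, so its derivative is negative somewhere. ∎

Formally, the profiles $F_\pm$ evolve by Burgers' equation with coefficient $\gamma_0$ in the slow time $\frac\varepsilon\alpha\int_0^se^{\nu s'}ds'$. They break when the slow time equals $1/(\gamma_0\mathcal F)$. We prove that this prediction is correct in (4.7) below.

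## §3. Estimates that hold up to the blowup time

Define the length of the circle in Hubble units, and the associated mean, by
$$\ell(s)=\int_{\mathbb T}\frac{dx}c,\qquad \langle\phi\rangle=\frac1\ell\int_{\mathbb T}\phi\,\frac{dx}c .$$
Then
$$[\partial_s,\partial]=q\,\partial,\qquad \ell'=-\langle q\rangle\ell,\qquad \langle\partial\phi\rangle=0,\qquad \langle\phi\rangle'=\langle\partial_s\phi\rangle-\big\langle(q-\langle q\rangle)\phi\big\rangle.\tag{3.1}$$

Put $p_\pm=\partial w_\pm$. Until the proofs of the theorems in §4, we assume that at some time $s_0<s_*$,
$$\ell\le\delta,\qquad |w|+|\partial w|\le\delta,\qquad \sigma:=\max_{x,\pm}(-p_\pm)>0,\qquad |X|^2\le\delta\sigma.\tag{3.2}$$
Here $\delta$ is small, and constants depend only on $K$ and $\alpha$.

Let $\tau=s-s_0$ and $\omega=\sigma e^{\nu\tau}$. Define $s_1$ by $\gamma_0\int_{s_0}^{s_1}\omega\,ds=2$, and let $\mathcal I=[s_0,\min\{s_1,s_*\})$. On $\mathcal I$ we have
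$$\omega\le\sigma+2\nu/\gamma_0\le C.\tag{3.3}$$

Let $\vartheta=\frac12\min\{q_0,1-K\}$ and
$$A(s)=\int_{\mathbb T}|\partial_xw|\,dx,\qquad G(s)=\sup_x|X|,\qquad \zeta=A+G^2,\qquad B(s)=\sup_x|w|+G+\zeta+\ell .$$
In Case II, replace $\sup|w|$ by $\sup|\beta|$ in the definition of $B$. Since $\int\partial_xw_\pm\,dx=0$, we have $A(s_0)\le4\sigma\ell(s_0)$.

We argue by continuous induction. Assume that, on an initial subinterval of $\mathcal I$,
$$A\le8\,\ell\omega,\qquad B\le\delta^{1/4}e^{-\vartheta\tau}.\tag{3.4}$$
These inequalities hold strictly at $s_0$. Since $q=q_0+O(B)$, they imply
$$\ell=\ell(s_0)e^{-q_0\tau}\big(1+O(\delta^{1/4})\big),\qquad \ell\omega=\sigma\ell(s_0)e^{m\tau}\big(1+O(\delta^{1/4})\big).\tag{3.5}$$

We first estimate the gravitational waves. The correction used here is a pointwise counterpart of the corrected energies for vacuum Gowdy spacetimes in [20].

**Lemma 3.1.** *Under (3.4), $G^2\le C\delta\,\omega\,e^{-\tau}$.*

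**Proof.** Only Case I needs proof. Write $X_\pm=Y\mp Z$, so that $Z=(\partial P,e^P\partial Q)$. By (2.2),
$$\partial_sY-\partial Z=(m-1)Y+O(BG),\qquad \partial_sZ-\partial Y=O(G).$$
Thus (3.1) gives
$$\langle Y\rangle'=(m-1)\langle Y\rangle+O(BG),\qquad \langle Z\rangle'=O(G).\tag{3.6}$$
Periodicity gives $\int P_x\,dx=0$ and
$$\int e^PQ_x\,dx=\int\big(1-e^{P(s,0)-P}\big)e^PQ_x\,dx=O(\ell^2G^2).$$
Hence $\langle Z\rangle=O(\ell G^2)$.

Define $\Psi$ by $\partial\Psi=Z-\langle Z\rangle$ and $\langle\Psi\rangle=0$. Then $\Psi=O(\ell G)$. By (3.1),
$$\partial(\partial_s\Psi-Y)=O(G),\qquad \langle\partial_s\Psi\rangle=O(\ell G).$$
Therefore $\partial_s\Psi=Y-\langle Y\rangle+O(\ell G)$, and
$$(\partial_s\pm\partial)\Psi=X_\mp-\langle Y\rangle+O(BG).$$
By (2.2) and (3.6), the functions $\hat X_\pm=X_\pm+\Psi-\langle Y\rangle$ satisfy
$$(\partial_s\pm\partial)\hat X_\pm=m\hat X_\pm+O(BG).\tag{3.7}$$

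The quantity $\sup|\hat X|+|\langle Y\rangle|$ is comparable to $G$. Integrate (3.6) in time and (3.7) along characteristics. Since $\int B\,ds\le C$, Gronwall's inequality gives $G\le CG(s_0)e^{m\tau}$. The lemma follows from (3.2) and $2m=\nu-1$. ∎

**Lemma 3.2.** *Under (3.4), there are smooth functions $\tilde p_\pm=p_\pm+O(\zeta)$ such that*
$$D_\pm\tilde p_\pm+\tilde p_\pm\,\partial\lambda_\pm-q\tilde p_\pm=\big(m+O(B)\big)\tilde p_\pm+O(\zeta)\big(1+|\tilde p_\mp|\big).\tag{3.8}$$

**Proof.** By (2.1) and (3.1),
$$\langle w_\pm\rangle'=\langle f_\pm\rangle-\big\langle(\lambda_\pm-\langle\lambda_\pm\rangle)p_\pm\big\rangle+O(A).$$
The middle term is $O(A^2/\ell)$, which is $O(A)$ by (3.3) and (3.4). The oscillation of $f_\pm$ on $\mathbb T$ is $O(\zeta)$. Thus, at every point,
$$\langle w_\pm\rangle'=f_\pm+O(\zeta).\tag{3.9}$$

We treat the upper sign; the other is symmetric. Applying $\partial$ to (2.1) gives
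$$D_+p_++p_+\partial\lambda_+-qp_+=\partial f_+.\tag{3.10}$$
By (2.3), we can write $f_+=f^0(w)+\sum_{j=\pm1}f^j(w)\xi_j$, where $\xi_{\pm1}=\xi_\pm$. From (3.9) and (2.2),
$$D_+\big(w_--\langle w_-\rangle\big)=(\lambda_+-\lambda_-)p_-+O(\zeta),\qquad D_+\xi_j=(\lambda_+-j)\,\partial\xi_j+O(\zeta).$$
The differences of speeds are bounded away from zero because $0<\kappa<1$. Put
$$\Theta=\frac{\partial_{w_-}f^0}{\lambda_+-\lambda_-}\big(w_--\langle w_-\rangle\big)+\sum_{j=\pm1}\frac{f^j}{\lambda_+-j}\,\xi_j=O(\zeta).$$
In $\partial f_+-D_+\Theta$, the terms containing $\partial\xi_j$ cancel, and so does the term $(\partial_{w_-}f^0)p_-$. Moreover, $D_+w=O(1+|p_-|)$, and $\partial_{w_+}f_+=m+O(B)$ by (2.6). Hence
$$\partial f_+-D_+\Theta=\big(m+O(B)\big)p_++O(\zeta)(1+|p_-|).$$
Finally, $\Theta\,\partial\lambda_+=O(\zeta)(|p_+|+|p_-|)$ and $\zeta\le B$. Thus $\tilde p_+=p_+-\Theta$ satisfies (3.8). ∎

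**Lemma 3.3.** *If $\delta$ is small, then on all of $\mathcal I$,*
$$A\le5\,\ell\omega,\qquad \zeta\le C\delta\,\omega\,e^{-2\vartheta\tau},\qquad B\le C\sqrt\delta\,e^{-\vartheta\tau},\qquad |w|\le C\delta.\tag{3.11}$$

**Proof.** It suffices to derive (3.11) from (3.4). The left side of (3.8) equals
$$c\,\big[\partial_s(\tilde p_\pm/c)+\partial_x(\lambda_\pm\tilde p_\pm)\big].$$
Multiply (3.8) by $c^{-1}\operatorname{sgn}\tilde p_\pm$ and integrate over $\mathbb T$. For $\tilde A=\int(|\tilde p_+|+|\tilde p_-|)\,dx/c$ we have $|\tilde A-A|\le C\ell\zeta$, and we obtain
$$\tilde A'\le(m+CB)\tilde A+C\ell G^2 .$$
By Lemma 3.1 and (3.5), the last term is at most $C\delta\sigma\ell(s_0)e^{(m-1)\tau}$. Gronwall's inequality yields $A\le(4+C\delta^{1/4})\ell\omega$. This proves the first bound. The second follows from it, Lemma 3.1 and (3.5).

By (2.4), $J(s,\cdot)$ has a zero. At that point $|\beta|\le CG^2$, so $\sup|\beta|\le C\zeta$.

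In Case I, (2.6) and (3.9) give
$$\langle z\rangle'=-\tfrac32(1-K)\langle z\rangle+O\big(\langle z\rangle^2+\zeta\big).$$
Since $\zeta\le C\delta e^{-2\vartheta\tau}$, we conclude that $|\langle z\rangle|\le C\delta e^{-\vartheta\tau}$. In Case II, $\langle z\rangle'=O(\zeta)$, so $|\langle z\rangle|\le C\delta$. In both cases $|z-\langle z\rangle|\le A$. Together with $G\le C\sqrt\delta\,e^{-\tau/2}$, these estimates give the last two bounds. ∎

## §4. The lower and upper bounds on the lifespan

We have $\partial\lambda_\pm=\gamma_\pm(p_++p_-)$, where $\gamma_\pm=\frac12(1-\lambda_\pm^2)=\gamma_0+O(B)$. To remove the product $p_+p_-$ we use Lax's integrating factor [12]. Define $h_\pm(\beta)$ by
$$h_\pm(0)=0,\qquad h_\pm'=\frac{2\gamma_\pm}{\lambda_\pm-\lambda_\mp}.$$
Since $2D_\pm\beta=f_++f_-+(\lambda_\pm-\lambda_\mp)p_\mp$, we get $D_\pm h_\pm=\gamma_\pm p_\mp+O(B)$. By (3.8), the functions $y_\pm=-e^{h_\pm}\tilde p_\pm$ satisfy
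$$D_\pm y_\pm=\big(\gamma_0+O(B)\big)y_\pm^2+\big(\nu+O(B)\big)y_\pm+O(\zeta)\big(1+|y_\mp|\big)\qquad\text{on }\mathcal I.\tag{4.1}$$

**Lemma 4.1.** *If (3.2) holds with $\delta$ small, then $s_*<s_1$ and*
$$\gamma_0\,\sigma\int_{s_0}^{s_*}e^{\nu(s-s_0)}\,ds=1+O(\sqrt\delta).\tag{4.2}$$

**Proof.** Let $M(s)=\max_{x,\pm}y_\pm$ and $L(s)=\max_{x,\pm}(-y_\pm)$. By (3.2) and (3.11),
$$M(s_0)=\sigma\big(1+O(\sqrt\delta)\big),\qquad L(s_0)\le C\delta .$$
Assume, on an initial subinterval of $\mathcal I$, that
$$M(s)\ge\tfrac12\omega(s),\qquad M(s)\ge\tfrac12M(s')\quad\text{for } s_0\le s'\le s.\tag{4.3}$$

Where $L\ge0$, equation (4.1) and Lemma A.3 give $L'\le-\frac{\gamma_0}2L^2+C(1+L+M)$. Together with (4.3), this implies
$$L\le C\big(1+\sqrt M\big).\tag{4.4}$$
In particular $|y_\pm|\le C(1+M)$. Also $\zeta\le C\delta e^{-2\vartheta\tau}M$, by (3.11) and (4.3). Evaluating (4.1) at a maximum point therefore gives, almost everywhere,
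$$M'=(\gamma_0+a_0)M^2+(\nu+a_1)M,\qquad |a_0|+|a_1|\le C\sqrt\delta\,e^{-\vartheta\tau}.\tag{4.5}$$
Since $\nu\ge0$, this improves (4.3). Hence (4.4) and (4.5) hold throughout $\mathcal I$.

Put $\Phi=\sigma\exp\int_{s_0}^s(\nu+a_1)=\omega\,(1+O(\sqrt\delta))$. The equation for $1/M$ is linear, and solving it yields
$$\frac{\Phi(s)}{M(s)}=\frac{\sigma}{M(s_0)}-\int_{s_0}^s(\gamma_0+a_0)\Phi=1-\gamma_0\int_{s_0}^s\omega+O(\sqrt\delta).\tag{4.6}$$

*Upper bound.* The left side of (4.6) is positive. Thus $\gamma_0\int_{s_0}^s\omega\le1+C\sqrt\delta$ on $\mathcal I$, and in particular $s_*<s_1$.

*Lower bound.* The middle expression in (4.6) has a limit as $s\to s_*$. If the limit were positive, $M$ would be bounded. Then $\partial w$ would be bounded by (4.4), while $w$ and $X$ are bounded by (3.11). This contradicts Lemma A.2. So the limit is zero, which is (4.2). ∎

**Lemma 4.2.** *Under the same assumptions, (1.5) holds along an integral curve of $D_+$ or $D_-$. In Case I, the maximal development is future timelike geodesically incomplete.*

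**Proof.** By (4.5) and $M\to\infty$, for $s$ near $s_*$ we have
$$\frac1{2\gamma_0}<(s_*-s)M<\frac2{\gamma_0}.$$
Let $\psi=\big(4\gamma_0(s_*-s)\big)^{-1}$. Wherever $y_\pm=\psi$, equation (4.1) gives
$$D_\pm y_\pm\le2\gamma_0\psi^2+\frac{C}{s_*-s}<\psi',$$
provided $s\ge s_2$ with $s_2$ close to $s_*$. Thus, if $y_\pm>\psi$ at some point, then $y_\pm\ge\psi$ along the backward characteristic as far as $s=s_2$.

Apply this at points where $M(s_n)$ is attained, with $s_n\uparrow s_*$. After passing to a subsequence, the sign is fixed and the positions of the characteristics at $s_2$ converge. Along the limiting characteristic $\mathcal C$ we have $y_\pm\ge\psi$ on $[s_2,s_*)$.

From $(1+K)\operatorname{div}u=-u(\ln\rho)$ and (2.1),
$$N\operatorname{div}u=\frac{\cosh\beta}{2\kappa}\big(|\lambda_+-v|\,p_++|\lambda_--v|\,p_-\big)+O(1).$$
On $\mathcal C$, one of $p_\pm$ is at most $-\psi/2+C$. The other is at most $C(s_*-s)^{-1/2}$, by (4.4). Since $\ln N$ is bounded, (1.5) follows.

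Now consider Case I. Because $\partial_s\ln c$ is bounded, $c$ extends continuously and positively to $s=s_*$. Let $x_*$ be the endpoint of $\mathcal C$. Timelike geodesics with constant $x_2,x_3$ and rapidity $\chi$ satisfy
$$\frac{dx}{ds}=c\tanh\chi,\qquad \frac{d\chi}{ds}=-\tanh\chi\;\partial_s\ln\Lambda-\partial\ln N .$$
The right sides are bounded, by (2.5). The solutions with $(x,\chi)=(x_*,0)$ at $s=s_n$ therefore have a subsequence converging to a geodesic $\mathcal G$ on $[0,s_*)$. This geodesic has finite length, and $x\to x_*$ along it.

On $\mathcal C$ we have $|dx/ds|\le\kappa'c$ with $\kappa'<1$. By uniform continuity of $c$, a small tilt of $\mathcal C$ remains timelike. Hence each point of $\mathcal C$ lies in the past of some point of $\mathcal G$, when both curves have the same $x_2,x_3$.

Suppose $\mathcal G$ had an endpoint $o$ in the maximal development. Then $\mathcal C$ would lie in the compact set $J^-(o)\cap J^+(\{s=0\})$, on which $\operatorname{div}u$ is bounded. This contradicts (1.5). ∎

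**Proof of Theorems 1.1 and 1.2.** Fix a small $\delta$. Choose $s_0$ so large that $\int dx/\bar c(s_0)<\delta/2$. In the next two paragraphs, constants may depend on $s_0$.

Assume (1.4) with $\varepsilon_0$ small. By Lemma A.2, the solution exists on $[0,s_0]$ and is $O(\varepsilon_0)$-close to the background in $C^1$. Equation (2.2) is a homogeneous linear system for $X$ with coefficients bounded in $C^1$, so $\|X(s)\|_{C^1}\le C\|X(0)\|_{C^1}$. Integrating (3.10) as in Lemma 3.3 gives $|A'|\le CA+C\|X(0)\|_{C^1}^2$. Hence
$$A(0)\le CA(s_0)+C\varepsilon_0A(0).$$

It follows that $0<A(0)\le CA(s_0)\le C\sigma$ and $G(s_0)^2\le C\varepsilon_0\sigma$. Thus (3.2) holds for small $\varepsilon_0$. Lemmas 3.3, 4.1 and 4.2, together with (2.5), prove Theorem 1.1(i) and the first assertion of Theorem 1.2.

Next consider the families of data. On $[0,s_0]$, the functions $w/\varepsilon$ and $X/\varepsilon$ are bounded in $C^2$, and $c\to\bar c$. By (2.6), compactness, and uniqueness for (2.7), $w/\varepsilon\to W$ in $C^1$. Therefore
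$$\lim_{\varepsilon\to0}\frac\sigma\varepsilon=\frac{e^{\nu s_0}}\alpha\,\mathcal F(s_0),\qquad \mathcal F(s_0):=\max_{x,\pm}\big(-e^{-ms_0}\partial_xW_\pm(s_0,x)\big).$$
By Lemma 2.1, $\mathcal F(s_0)\to\mathcal F>0$ as $s_0\to\infty$. Since $G(s_0)^2=O(\varepsilon^2)$, condition (3.2) holds for small $\varepsilon$.

The constant in (4.2) does not depend on $s_0$. Let first $\varepsilon\to0$, then $s_0\to\infty$, and then $\delta\to0$. We obtain
$$\lim_{\varepsilon\to0}\frac\varepsilon\alpha\int_0^{s_*}e^{\nu s}\,ds=\frac1{\gamma_0\mathcal F}.\tag{4.7}$$

In Case II, $T_\varepsilon=e^{s_*/\alpha}$, and (1.8) follows.

In Case I, (2.5) gives $\partial_s\ln N=1/\alpha+O(B)$ for $s\ge s_0$. By (3.11),
$$N=\alpha^{-1}e^{s/\alpha}\big(1+o(1)+O(\sqrt\delta)\big)\qquad\text{uniformly on }[0,s_*)\times\mathbb T .$$
Since $\delta$ is arbitrary, $T_\varepsilon e^{-s_*/\alpha}\to1$. As $\alpha\nu=2K/(1+K)$, formula (4.7) becomes (1.7). ∎

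## §5. Breakdown for compactly supported perturbations

In this section $K\ge1/3$, so $m\ge0$. We work in a strip behind an outgoing sound front, as in [9] and [14].

For a spherically symmetric solution, let $R$ be the area radius and let $n$ be the outward unit radial vector orthogonal to $u$. Put
$$U=u(R),\qquad V=n(R),\qquad \mu=1+U^2-V^2,\qquad \varrho=R^2\rho,\qquad l=\frac\kappa{1+K}\ln\rho .$$
The Misner–Sharp equations [11] read
$$\begin{aligned}u(U)&=-\kappa V\,n(l)-\frac{\mu+K\varrho}{2R},& u(l)&=-\kappa\Big(\frac{n(U)}V+\frac{2U}R\Big),\\ R\,u(\mu)&=-U(\mu+K\varrho),& R\,n(\mu)&=V(\varrho-\mu).\end{aligned}\tag{5.1}$$
Where $\mu<1$ and $V>0$, write $(U,V)=\sqrt{1-\mu}\,(\sinh\beta,\cosh\beta)$. Then (5.1) gives
$$R(u\pm\kappa n)(\beta\pm l)=g_\pm:=-\frac{V(\mu+K\varrho)}{2(1-\mu)}\pm\kappa U\Big(\frac{\varrho-\mu}{2(1-\mu)}-2\Big).\tag{5.2}$$

**The data.** Let $\eta_*=\kappa/q_0=2\kappa/(1+3K)$, which is less than $1$. For a small $\delta$, fix a smooth function $\varphi\not\equiv0$ supported in $\{\eta_*-\delta<\alpha R<\eta_*\}$, with $\max\varphi'\le\frac14\max(-\varphi')$. On a slice orthogonal to $u$, take
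$$\rho=3\alpha^2,\qquad U=\alpha R+\varepsilon\varphi(R),\qquad V^2=1+U^2-\alpha^2R^2 .$$
The induced metric is $V^{-2}dR^2+R^2g_{S^2}$, and the principal expansion rates are $dU/dR$, $U/R$, $U/R$. Since $\mu=\alpha^2R^2$, the constraints hold. These data agree with those of (1.2) outside the annulus, and they converge to them as $\varepsilon\to0$.

**The coordinates.** Let $z=\frac\kappa{1+K}\ln(\rho/\bar\rho(s))$. The Euler equations allow comoving coordinates in which
$$g=-N^2ds^2+\Lambda^2dx^2+R^2g_{S^2},\qquad N=\bar c\,e^{s-\kappa z},\qquad R=xe^{s+r},\qquad \Lambda=e^{s-2r-z/\kappa}.$$
The label $x$ is fixed on $s=0$ by $x^2dx=R^2dR/V$, with $x=R$ beyond the annulus. It is transported by the flow of $Nu$.

In this section put $\partial=\bar c\,\partial_x$, $\eta=x/\bar c$, and
$$w_\pm=\beta-\operatorname{artanh}\eta\pm z,\qquad \mathbf w=(w_+,\,w_-,\,r,\,\mu-\eta^2).$$
The Friedmann solution corresponds to $\mathbf w=0$. Equation (5.2) becomes
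$$(\partial_s\pm\lambda\partial)w_\pm=f_\pm(\eta,\mathbf w):=\frac{e^{-\kappa z-r}}{\eta}\,g_\pm+\frac{q_0\eta\mp\lambda}{1-\eta^2}\pm3\kappa,\tag{5.3}$$
where $\lambda=\kappa e^{2r+(1-K)z/\kappa}$ and $\varrho=3\eta^2e^{2r+(1+K)z/\kappa}$.

By (5.1) and the definitions of $U$ and $V$, the derivatives $\partial_s$ and $\partial$ of $r$ and of $\mu-\eta^2$ are smooth functions of $(\eta,\mathbf w)$. These functions and $f_\pm$ vanish at $\mathbf w=0$.

At $\mathbf w=0$, with $\Delta=1-\eta^2$, one has
$$g_+=\frac{\kappa\eta^3-q_0\eta^2}{\Delta}-2\kappa\eta,\qquad \partial_\beta g_+=\frac{\kappa\eta^2-q_0\eta^3}{\Delta}-2\kappa,\qquad \partial_zg_+=\frac{(q_0+1)\eta^2(\eta-\kappa)}{\Delta}.$$
Consequently,
$$\partial_{w_+}f_+(\eta,0)=\frac{\partial_\beta g_++\partial_zg_+-\kappa g_+}{2\eta}-\frac{1-K}{2\Delta}=m-\frac\kappa\eta.\tag{5.4}$$

**Proof of Theorem 1.3.** Suppose that all flow lines are future complete. The coordinates then extend along a flow line as long as $N$ is bounded on finite intervals of $s$. The estimates below provide this bound, so the solution is smooth wherever we use it.

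For $V>0$, the evolution equations for $(U,l,\mu,R)$ form a symmetrizable hyperbolic system with characteristic directions $u$ and $u\pm\kappa n$. The curve $\eta=\eta_*$ is an outgoing sound ray of (1.2). By uniqueness, the solution equals (1.2) for $\eta\ge\eta_*$.

Consider the strip $\eta_*-\ell(s)\le\eta\le\eta_*$ whose inner boundary is the integral curve of $D=\partial_s+\lambda\partial$ starting at the inner edge of the annulus. Let $\zeta(s)$ be the supremum of $|\mathbf w|$ over its section at time $s$. For small $\varepsilon$,
$$\ell(0)\le2\delta,\qquad \ell'=-q_0\ell+O(\zeta).\tag{5.5}$$

Set $p_\pm=\partial w_\pm$. As long as $\ell$ and $\zeta$ are small, (5.3) and (5.4) give
$$Dp_+=-\frac{\gamma_0\lambda}\kappa\,p_+(p_+-p_-)+\big(m+O(\ell+\zeta)\big)p_++(\partial_{w_-}f_+)\,p_-+O(\zeta),$$
$$Dw_-=2\lambda p_-+O(\zeta).$$
Define
$$h=-\frac{\gamma_0w_-}{2\kappa},\qquad y=-e^hp_++\int_0^{w_-}\frac{e^h\,\partial_{w_-}f_+}{2\lambda}\,dw_-,$$
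where $\eta$, $w_+$, $r$ and $\mu$ are held fixed in the integral. The $D$-derivatives of these four variables are bounded. All terms containing $p_-$ cancel in $Dy$, and we obtain
$$Dy=\big(\gamma_0+O(\zeta)\big)y^2+\big(m+O(\ell+\zeta)\big)y+O(\zeta).\tag{5.6}$$

Let $M=\max y$ and $L=\max(-y)\ge0$ over the section. Initially, $p_+=\varepsilon\varphi'/\alpha+O(\varepsilon\sup|\varphi|)+o(\varepsilon)$. Thus, for small $\delta$ and then small $\varepsilon$,
$$M(0)>0,\qquad L(0)\le\tfrac12M(0),\qquad \zeta(0)\le C\delta M(0).$$

*Step 1: $M$ reaches a fixed size.* Put $d(s)=\delta e^{-q_0s/2}$. We choose a large $C_1$, a small $M_0$, and then $\delta$ and $\varepsilon$, in this order. As long as $M\le M_0$, assume
$$\ell\le4d,\qquad \zeta\le C_1dM,\qquad L\le M,\qquad M(s')\le2M(s)\quad(s'\le s).\tag{5.7}$$

Integration in $x$ from the outer boundary gives
$$|w_+|+|r|+|\mu-\eta^2|\le Cd\,(M+\zeta).$$
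Along an incoming characteristic, $d\eta/ds=-\lambda-q_0\eta\le-\kappa$. Traced backwards, it reaches the outer boundary or $s=0$ within time $Cd$. Hence (5.3) gives $|w_-|\le CdM+CC_1d^2M$. The constants $C$ so far do not depend on $C_1$, so the bound for $\zeta$ improves.

Next, (5.5) gives $\ell\le(2+CC_1M_0)d\le3d$.

Finally, (5.6) and Lemma A.3, applied in characteristic labels, yield
$$M'\ge\tfrac12\gamma_0M^2+(m-Cd)M,\qquad L'\le(m+Cd)L+CdM.\tag{5.8}$$
Since $m\ge0$ and $\int_0^\infty d\,ds\le C\delta$, we get $L/M\le\frac12+C\delta$ and $M(s')\le e^{C\delta}M(s)$. This closes (5.7).

By the first inequality in (5.8), $M$ reaches $M_0$ at a finite time $s_1$. At that time $\ell+\zeta\le C\delta$.

*Step 2: blowup.* Consider the interval $[s_1,\,s_1+8/(\gamma_0M_0)]$, whose length does not depend on $\delta$. Integrate the equations for $\mathbf w$ along their characteristics and use (5.5). Gronwall's inequality gives $\ell+\zeta\le C'\delta$ on this interval.

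For small $\delta$, equation (5.6) then implies $M'\ge\frac14\gamma_0M^2$. So $M$ becomes infinite no later than $s_1+4/(\gamma_0M_0)$. This contradicts smoothness. ∎

## Appendix. Some auxiliary lemmas

The areal form of the Einstein–Euler equations is standard; see [13]. Normalized variables of this kind are used in [3]. We derive the form needed above.

**Lemma A.1.** *For (1.3), equations (1.1) imply (2.1)–(2.5). Conversely, a solution $(w,c,P,Q)$ of (2.1)–(2.3) that satisfies (2.4) initially satisfies it at all times, and determines a solution of (1.1) through (2.5).*

**Proof.** Let $R=e^s$. Regard $\phi=(P,Q)$ as a map into the plane with metric $dP^2+e^{2P}dQ^2$. The mixed components of (1.1) vanish by the symmetry $(x_2,x_3)\mapsto-(x_2,x_3)$. The trace-free part along the orbits is the wave map equation
$$\nabla_s(e^{2s}c^{-1}\phi_s)-\nabla_x(e^{2s}c\,\phi_x)=0 .$$
In the frame $(\partial_P,e^{-P}\partial_Q)$, this is (2.2).

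On the quotient with metric $-N^2ds^2+\Lambda^2dx^2$, the Einstein equations are
$$-\frac2R\nabla_a\nabla_bR+\Big(\frac{2\Box R}R+\frac{|\nabla R|^2}{R^2}\Big)g_{ab}=T_{ab}+\frac12\phi_a\cdot\phi_b-\frac14|\nabla\phi|^2g_{ab},\tag{A.1}$$
where $T$ is the right side of (1.1). Use the frame $e_0=N^{-1}\partial_s$, $e_1=\Lambda^{-1}\partial_x$. After multiplication by $N^2$, the $00$, $11$ and $01$ components of the left side are
$$2\partial_s\ln\Lambda+1,\qquad 2\partial_s\ln N-3,\qquad 2\,\partial\ln N .$$
Those of the right side are $E$, $S$ and $-J$. This gives (2.5), and also $\partial_s\ln c=2-\frac12(E-S)=q$.

With $n=\sinh\beta\,e_0+\cosh\beta\,e_1$, the Euler equations are
$$\begin{aligned}u(\ln\rho)+(1+K)\big(n(\beta)+\cosh\beta\;e_0\ln\Lambda+\sinh\beta\;e_1\ln N+2u(\ln R)\big)&=0,\\ K\,n(\ln\rho)+(1+K)\big(u(\beta)+\sinh\beta\;e_0\ln\Lambda+\cosh\beta\;e_1\ln N\big)&=0.\end{aligned}\tag{A.2}$$
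Their characteristic form is
$$D_\pm\Big(\beta\pm\frac\kappa{1+K}\ln\rho\Big)=-\lambda_\pm\partial_s\ln\Lambda-\partial\ln N\mp\frac{2\kappa}{1\pm\kappa v}.\tag{A.3}$$
Substituting $\rho=3\Omega/N^2$ and (2.5) gives (2.1) and (2.3).

For the converse, note that the Euler and wave map equations imply the momentum balance
$$e_0\Big(\frac J{N^2}\Big)+e_1\Big(\frac S{N^2}\Big)+2e_0(\ln\Lambda R)\,\frac J{N^2}+e_1(\ln N)\,\frac{E+S}{N^2}=0 .$$
When the derivatives of $N$ and $\Lambda$ are replaced by their values from (2.5), this becomes
$$\partial_s(J/c)+\partial_xS=0.\tag{A.4}$$
The computation is pointwise, and at any single point the first derivatives of $N$ can be prescribed by (2.5). Hence (A.4) holds for every solution of the reduced system.

It follows that (2.4) is preserved, and that the form $\frac12(S+3)\,ds-\frac J{2c}\,dx$ is exact. Let $\ln N$ be a primitive, and put $\Lambda=N/c$ and $\rho=3\Omega/N^2$. Then (A.1), (A.2) and the wave map equation hold. The remaining Einstein equation is the trace along the orbits. It follows from the contracted Bianchi identity, because $dR\neq0$. ∎

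The next lemma follows from the classical local theory for diagonal hyperbolic systems in one space variable; see [7, Chapter 4]. For maximal Cauchy developments, see [1].

**Lemma A.2.** *Smooth data for (2.1), (2.2) have a unique smooth solution, which continues as long as $(w,X,\ln c)$ is bounded in $C^1$. On a fixed interval, data sufficiently close to the background in $C^k$, $k=1,2$, give solutions that stay close in $C^k$, with a linear bound. If $s_*<\infty$, then $|w|+|\partial w|+|X|$ is unbounded.*

**Proof of the last assertion.** If this quantity is bounded, then $\ln c$ and $\partial_x\ln c$ are bounded by (2.1). Differentiating (2.2) gives a linear diagonal system for $\partial_xX$ with bounded coefficients and sources. So the $C^1$ norm is bounded and the solution continues. ∎

**Lemma A.3.** *Let $y$ and $\partial_sy$ be continuous on the product of an interval and a compact set. Then $M(s)=\max_xy(s,x)$ is locally Lipschitz. Wherever $M$ is differentiable, $M'(s)=\partial_sy(s,x)$ at every maximum point $x$.*

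**Proof.** The Lipschitz bound follows from that of $y$. The function $M-y(\cdot,x)$ is nonnegative and vanishes at $s$, so its derivative vanishes there. ∎

## References

[1] Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford University Press, 2009.

[2] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, European Mathematical Society, 2007.

[3] H. van Elst, C. Uggla, J. Wainwright, Dynamical systems approach to $G_2$ cosmology, *Class. Quantum Grav.* 19 (2002), 51–82.

[4] D. Fajman, M. Maliborski, M. Ofner, T. Oliynyk, Z. Wyatt, Phase transition between shock formation and stability in cosmological fluids, arXiv preprint, 2024.

[5] D. Fajman, M. Ofner, T. Oliynyk, Z. Wyatt, Stability of fluids in spacetimes with decelerated expansion, arXiv preprint, 2025.

[6] T. Harada, Stability criterion for self-similar solutions with perfect fluids in general relativity, *Class. Quantum Grav.* 18 (2001), 4549–4567.

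[7] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[8] F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* 27 (1974), 377–405.

[9] F. John, Blow-up of radial solutions of $u_{tt}=c^2(u_t)\Delta u$ in three space dimensions, *Mat. Apl. Comput.* 4 (1985), 3–18.

[10] S. Klainerman, Q. Wang, S. Yang, P. Yu, Inevitable shock formation for 3-D compressible Euler flows, arXiv:2608.09843.

[11] C. W. Misner, D. H. Sharp, Relativistic equations for adiabatic, spherically symmetric gravitational collapse, *Phys. Rev.* 136 (1964), B571–B576.

[12] P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, *J. Math. Phys.* 5 (1964), 611–613.

[13] P. G. LeFloch, A. D. Rendall, A global foliation of Einstein–Euler spacetimes with Gowdy-symmetry on $T^3$, *Arch. Ration. Mech. Anal.* 201 (2011), 841–870.

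[14] J. Li, I. Witt, H. Yin, On the blowup and lifespan of smooth solutions to a class of 2-D nonlinear wave equations with small initial data, arXiv:1110.0662.

[15] C. Lübbe, J. A. Valiente Kroon, A conformal approach for the analysis of the non-linear stability of radiation cosmologies, *Ann. Physics* 328 (2013), 1–25.

[16] E. Marshall, Instability of slowly expanding FLRW spacetimes, arXiv:2502.08095.

[17] U.-L. Pen, N. Turok, Shocks in the early universe, *Phys. Rev. Lett.* 117 (2016), 131301.

[18] T. A. Oliynyk, Future stability of the FLRW fluid solutions in the presence of a positive cosmological constant, *Comm. Math. Phys.* 346 (2016), 293–312.

[19] A. D. Rendall, F. Ståhl, Shock waves in plane symmetric spacetimes, *Comm. Partial Differential Equations* 33 (2008), 2020–2039.

[20] H. Ringström, On a wave map equation arising in general relativity, *Comm. Pure Appl. Math.* 57 (2004), 657–703.

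[21] I. Rodnianski, J. Speck, The nonlinear future stability of the FLRW family of solutions to the irrotational Euler–Einstein system with a positive cosmological constant, *J. Eur. Math. Soc.* 15 (2013), 2369–2462.

[22] J. Speck, The nonlinear future stability of the FLRW family of solutions to the Euler–Einstein system with a positive cosmological constant, *Selecta Math.* 18 (2012), 633–715.

[23] J. Speck, The stabilizing effect of spacetime expansion on relativistic fluids with sharp results for the radiation equation of state, *Arch. Ration. Mech. Anal.* 210 (2013), 535–579.
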